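\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[bookmarksnumbered=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ohf}{\omega^{\mathrm{HF}}}
\newcommand{\op}{\omega^{\perp}}
\newcommand{\dG}{d\Gamma}
\newcommand{\D}{\mathsf{D}}
\newcommand{\wV}{\widehat{V}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Mean-field Evolution of Arbitrary Slater Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

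\begin{document}
\maketitle

\begin{abstract}
We study $N$ fermions in three dimensions in the coupled mean-field and semiclassical regime $\hbar=N^{-1/3}$. Benedikter, Porta and Schlein derived the time-dependent Hartree-Fock equation in this regime for initial data satisfying semiclassical commutator bounds. We show that no such assumption is needed. For the same interactions, every Slater determinant follows the Hartree-Fock dynamics, with a relative error at most $Ce^{C|t|}N^{-1/3}$ in every Schatten norm. More precisely, we find the optimal error bound in terms of the size of the commutators, over the whole range from semiclassical to arbitrary data. Convergence in trace norm extends to all bounded potentials with bounded second derivatives, and beyond, up to a sharp logarithmic threshold. It fails for a potential that is of class $C^{1,\alpha}$ for every $\alpha<1$.
\end{abstract}

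\section{Introduction}

A gas of $N$ fermions filling a region of unit size in $\bR^3$ has momenta of order $N^{1/3}$. Let the interaction energy be comparable with the kinetic energy, and take as unit of time the time in which a particle crosses the region. The wave function then solves
\begin{equation}\label{eq:schr}
i\hbar\partial_t\psi_t=\Big[\sum_{j=1}^N-\hbar^2\Delta_j+\frac1N\sum_{i<j}^N V(x_i-x_j)\Big]\psi_t,\qquad \hbar=N^{-1/3}.
\end{equation}
Throughout the paper $V$ is real, even and bounded. We denote by $\gamma_t$ the one-particle reduced density of $\psi_t$, with $\tr\gamma_t=N$.

\medskip

If $\psi_0$ is a Slater determinant, then $\gamma_0$ is an orthogonal projection $\omega$ of rank $N$. Hartree-Fock theory predicts that $\gamma_t$ stays close to the projection $\ohf_t$ solving
\begin{equation}\label{eq:HF}
i\hbar\partial_t\ohf_t=\big[-\hbar^2\Delta+V*\rho^{\mathrm{HF}}_t-X_t,\ \ohf_t\big],\qquad \ohf_0=\omega,
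\end{equation}
where $\rho^{\mathrm{HF}}_t(x)=N^{-1}\ohf_t(x;x)$ and $X_t(x;y)=N^{-1}V(x-y)\ohf_t(x;y)$.

\medskip

Benedikter, Porta and Schlein \cite{BPS} proved this prediction for $V\in L^1$ with $\int(1+|q|)^2|\wV(q)|\,dq<\infty$, provided that $\omega$ has a semiclassical structure, in the sense that
\begin{equation}\label{eq:sc}
\tr\big|[e^{iq\cdot x},\omega]\big|\le CN\hbar\,(1+|q|),\qquad \tr\big|[\hbar\nabla,\omega]\big|\le CN\hbar .
\end{equation}
Their bounds on $\gamma_t-\ohf_t$ are of order one in Hilbert-Schmidt norm and of order $N^{1/6}$ in trace norm, and are doubly exponential in time.

\medskip

The role of (\ref{eq:sc}) is to cancel a factor $\hbar^{-1}$ in the exponent of a Gronwall estimate. If the constant in (\ref{eq:sc}) is replaced by a large number $\lambda$, the resulting error is exponential in $\lambda$, and it gives no information for $\lambda\gg\log N$. The bounds (\ref{eq:sc}) hold for spectral projections of suitable Schr\"odinger operators \cite{FM}, but they do not follow from a bound on the energy. For example, if a positive fraction of the orbitals is split coherently between two regions, then $\lambda$ is of order $N^{1/3}$. The authors of \cite{BPS} did not expect the Hartree-Fock approximation to hold for general Slater determinants.

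\medskip

We prove that it does. Let $\|\cdot\|_r$ denote the Schatten norms, and set
\begin{equation}\label{eq:kappa}
\kappa=N\hbar+\sup_{|q|^2+|y|^2\le1}\tr\big|[e^{iq\cdot x+\hbar y\cdot\nabla},\omega]\big| .
\end{equation}
Every projection of rank $N$ has $N\hbar\le\kappa\le3N$, and (\ref{eq:sc}) implies $\kappa\le CN\hbar$. Our main result, Theorem \ref{thm:main}, states that for every Slater determinant
\begin{equation}\label{eq:intro}
\|\gamma_t-\ohf_t\|_r\le Ce^{C|t|}\,\frac{\kappa^{1+1/r}}{(N\hbar)^2},\qquad 1\le r\le\infty,
\end{equation}
where $C$ depends only on $V$. In particular the relative error is always $O(N^{-1/3})$. The orbitals are not assumed to be regular, localized or of finite energy. Theorem \ref{thm:opt} shows that (\ref{eq:intro}) is optimal for every $r$ and every size of $\kappa$, and that the growth in time cannot be subexponential.

\medskip

There is a simple heuristic explanation of (\ref{eq:intro}). In a Slater determinant the mean field fluctuates by at most $\sqrt\kappa/N$. Over a unit time this produces a random phase of size $\sqrt\kappa/(N\hbar)$, which is small even for $\kappa\simeq N$. The phase has mean zero, so it changes $\gamma_t$ at second order. It affects about $\kappa$ orbitals.

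\medskip

We also determine how much regularity of $V$ a statement about all Slater determinants requires. By Theorem \ref{thm:rough}, the trace norm of the error is at most $N^{2/3+o(1)}$ for every $V\in W^{2,\infty}$, the class familiar from the classical mean-field limit. The same holds if the $B^2_{\infty,1}$ norm of the part of $V$ with frequencies below $\Lambda$ is $o(\log^2\Lambda)$. By Theorem \ref{thm:opt}, convergence can fail if this norm is $O(\log^2\Lambda)$.

\medskip

The regime (\ref{eq:schr}) was first studied in \cite{NS,Sp}, where the Vlasov equation was derived. The Hartree equation was obtained in \cite{EESY} for analytic potentials and short times. The method of \cite{BPS} has been extended to mixed states \cite{BJPSS}, other dimensions \cite{BD}, extended gases \cite{FPS}, states with pairing \cite{MPS} and magnetic fields \cite{BBMN}, and a first-quantized approach is given in \cite{PP}. Singular potentials are considered in \cite{PRSS}, under assumptions on the Hartree-Fock solution, and in \cite{CLS}, for regular mixed states. These derivations of quantum effective equations in the regime (\ref{eq:schr}) all assume some form of semiclassical regularity. Arbitrary Slater determinants are allowed in \cite{BGGM}, but at fixed $\hbar$. For tensor product initial states, which are not fermionic, mean-field estimates uniform in $\hbar$ are known in weak topologies \cite{GMP,GP,GLW}. Among these works, the one by Golse and Paul \cite{GP} is closest in method to the proof of (\ref{eq:intro}).

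\section{Fock space representation and main results}\label{sec:results}

Let $\cF=\bigoplus_{n\ge0}L^2_a(\bR^{3n})$ be the fermionic Fock space. On its $n$-particle sector we put
\[ H^{(n)}=\sum_{j=1}^n-\hbar^2\Delta_j+\frac1N\sum_{i<j}^nV(x_i-x_j),\qquad U_t=e^{-iH^{(n)}t/\hbar},\qquad \dG(B)=\sum_{j=1}^nB^{(j)} . \]
Here $B^{(j)}$ is the one-particle operator $B$ acting on particle $j$. For $\psi\in\cF$ we write $\psi_t=U_t\psi$, and we define $\gamma_t$ by $\tr B\gamma_t=\langle\psi_t,\dG(B)\psi_t\rangle$. If $\|\psi\|=1$, then $0\le\gamma_t\le1$.

\medskip

Let $\omega$ be an orthogonal projection of rank $N$, and let $\op=1-\omega$. The operator
\[ \cN(\omega)=\dG(\op)+\big(N-\dG(\omega)\big) \]
counts the particles outside $\Ran\omega$ and the holes inside it. Its kernel is spanned by the Slater determinant of $\omega$. We say that $\psi$ has \emph{no holes} if $\dG(\omega)\psi=N\psi$.

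\medskip

Along with $\ohf_t$ we use the solution of the Hartree equation
\begin{equation}\label{eq:H}
i\hbar\partial_t\omega_t=[-\hbar^2\Delta+V*\rho_t,\omega_t],\qquad \rho_t(x)=N^{-1}\omega_t(x;x),\qquad\omega_0=\omega .
\end{equation}
For bounded $V$, both equations have unique global mild solutions, and these are projections of rank $N$ \cite{BDF}.

\medskip

For $z=(q,y)\in\bR^6$ let $\tau_z=e^{iq\cdot x+\hbar y\cdot\nabla}$ and $e_q=e^{iq\cdot x}$. The operator $\tau_z$ translates phase space by a distance $\hbar|z|$. We set
\[ \ell_r(B)=\sup_{|z|\le1}\|[\tau_z,B]\|_r,\qquad \ell=\ell_\infty,\qquad \jp z=1+|z| . \]
The operator norm is written $\|\cdot\|$. The Weyl relations give
\begin{equation}\label{eq:ell}
\|[\tau_z,B]\|_r\le\jp z\,\ell_r(B),\qquad \ell_r(B)\le2\|B\|_r,\qquad \ell(\tau_z)\le\hbar|z| .
\end{equation}

\begin{thm}\label{thm:main}
Let $\hbar=N^{-1/3}$. Assume that $V(x)=\int e^{iq\cdot x}\,\wV(dq)$ for a measure $\wV$ with
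\begin{equation}\label{eq:V}
\int\jp q^2\,|\wV|(dq)<\infty .
\end{equation}
There is a constant $C$, depending only on this integral, with the following property. Let $\omega$ be any orthogonal projection of rank $N$ on $L^2(\bR^3)$, and set $\kappa=N\hbar+\ell_1(\omega)$ and $\lambda=\kappa/(N\hbar)$.

If $\psi$ is the Slater determinant of $\omega$, then for all $t\in\bR$, $1\le r\le\infty$ and all bounded $B$,
\begin{align}
\|\gamma_t-\ohf_t\|_r&\le Ce^{C|t|}\,\frac{\kappa^{1+1/r}}{(N\hbar)^2},\label{eq:main}\\
\big|\tr B(\gamma_t-\ohf_t)\big|&\le Ce^{C|t|}\lambda^2\,\ell(B).\label{eq:obs}
\end{align}
If $\psi\in\cF$ is any normalized vector with $K=\langle\psi,(\cN(\omega)+1)\psi\rangle<\infty$, then
\begin{equation}\label{eq:pert}
\|\gamma_t-\ohf_t\|_2\le Ce^{C|t|}\lambda\sqrt K,\qquad
\|\gamma_t-\ohf_t\|_1\le Ce^{C|t|}\big(\lambda\sqrt{NK}+\lambda^2K\big).
\end{equation}
If, in addition, $\psi$ has no holes, then
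\begin{equation}\label{eq:noholes}
\|\gamma_t-\ohf_t\|_1\le Ce^{C|t|}\lambda^2\,\big\langle\psi,(\cN(\omega)+1)^{3/2}\psi\big\rangle .
\end{equation}
All these bounds also hold with $\omega_t$ in place of $\ohf_t$.
\end{thm}

{\it Remarks.}
\begin{itemize}
\item For Slater determinants and fixed $t$ and $z$, the two ends of the range of $\kappa$ give the following errors.
\begin{center}
\begin{tabular}{l|cccc}
 & $\|\cdot\|_1$ & $\|\cdot\|_2$ & $\|\cdot\|$ & tested against $\tau_z$\\ \hline
arbitrary $\omega$ & $N^{2/3}$ & $N^{1/6}$ & $N^{-1/3}$ & $N^{1/3}$\\
$\omega$ satisfying (\ref{eq:sc}) & $1$ & $N^{-1/3}$ & $N^{-2/3}$ & $N^{-1/3}$
\end{tabular}
\end{center}
The operator norm bound means that the occupation of each individual orbital is predicted correctly. The relative error tends to zero for $|t|\le c\log N$.
\item In \cite{BPS} the initial state is $\psi=R\,\xi$, where $R$ is the particle-hole transformation of $\omega$. One has $R^*\cN(\omega)R=\dG(1)$, and the condition $\dG(\omega)\xi=0$ used there says that $\psi$ has no holes. The case $\lambda\le C$ of (\ref{eq:pert}) and (\ref{eq:noholes}) therefore implies all four estimates of \cite[Theorem 2.1]{BPS}.
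\end{itemize}

To treat less regular potentials, fix a radial $\chi\in C_c^\infty(\bR^3)$ supported in $|q|\le1$ and equal to one for $|q|\le1/2$. For a bounded function $F$ put $F_0=\chi(-i\nabla)F$ and $F_l=\chi(-i2^{-l}\nabla)F-\chi(-i2^{1-l}\nabla)F$ for $l\ge1$. The norm of the Besov space $B^s_{\infty,1}$ is
\[ \|F\|_{(s)}=\sum_{l\ge0}2^{sl}\|F_l\|_\infty . \]
Note that $\|V\|_{(2)}$ is bounded by a multiple of the integral (\ref{eq:V}).

\begin{thm}\label{thm:rough}
Let $\hbar=N^{-1/3}$ and $V\in W^{1,\infty}(\bR^3)$, and set
\[ M_N=1+\|V\|_{W^{1,\infty}}+\sum_{2^l\le N^2}4^l\|V_l\|_\infty . \]
There is a universal constant $C$ such that, for every $N$-particle Slater determinant and all $t\in\bR$,
\begin{equation}\label{eq:rough}
\|\gamma_t-\ohf_t\|_1+\|\gamma_t-\omega_t\|_1\le CM_N\exp\big(C\sqrt{M_N}\,|t|\big)\,N^{2/3}.
\end{equation}
\end{thm}

If $V\in B^2_{\infty,1}$, then $M_N$ is bounded. If $V\in W^{2,\infty}$, then $M_N=O(\log N)$. Whenever $M_N=o(\log^2N)$, the right side of (\ref{eq:rough}) is $N^{2/3+o(1)}$ on every bounded time interval.

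\medskip

Our lower bounds hold for every approximation by a Slater determinant, whatever equation it solves. Let $\dist_r(\gamma)$ be the infimum of $\|\gamma-\Pi\|_r$ over all orthogonal projections $\Pi$.

\begin{thm}\label{thm:opt}
Let $\hbar=N^{-1/3}$. In each of the following statements, the initial state is the Slater determinant of a projection $\omega$ of rank $N$ with $\tr(-\hbar^2\Delta)\omega\le CN$.
\begin{itemize}
\item[(i)] There are $V\in C_c^\infty(\bR^3)$ and $c>0$ such that, for all large $N$ and all integers $m\in[N\hbar,N]$, some $\omega$ with $\kappa\le Cm$ and $\tr x^2\omega\le CN$ satisfies
\[ \dist_r(\gamma_1)\ge c\,\frac{m^{1+1/r}}{(N\hbar)^2}\qquad\text{for all }1\le r\le\infty . \]
\item[(ii)] There is a $V$ satisfying (\ref{eq:V}) such that, for all large even $N$, one has $\dist_1(\gamma_t)\ge N/3$ for some $\omega$ and some $t\in[0,\log N]$.
\item[(iii)] There is a $V\in L^1\cap W^{1,\infty}$, of class $C^{1,\alpha}$ for all $\alpha<1$ and with $M_N=O(\log^2N)$, such that, for infinitely many $N$, one has $\dist_1(\gamma_t)\ge N/3$ for some $\omega$ and some $t\in[0,1]$.
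\end{itemize}
\end{thm}

{\it Remarks.}
\begin{itemize}
\item The small parameter for arbitrary data is $1/(N\hbar^2)$; see Proposition \ref{prp:besov}, where $N$ and $\hbar$ are independent. In two dimensions, where $\hbar=N^{-1/2}$, this parameter equals one. There the construction used for (i), with $m=N$, gives an error of order $N$.
\item We prove the dependence on $\kappa$ and the operator norm bound only under (\ref{eq:V}). We do not know whether the factor $N^{o(1)}$ can be removed for general $V\in W^{2,\infty}$.
\end{itemize}

To prove Theorem \ref{thm:main} we do not apply Gronwall's lemma to the number of excitations. We apply it to the fluctuations of one-particle observables $B$ with $\ell(B)$ of order $\hbar$. The factor $\hbar^{-1}$ is then cancelled by the observable, whatever the state. The equation of motion that we use, and this way of closing it, go back to Golse and Paul \cite{GP}. Here we extend the argument to products of two fluctuations and to their covariance, keeping track of $\kappa$.

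\medskip

That proof factorizes $V(x-y)$ by the Fourier transform, which is not possible in Theorem \ref{thm:rough}. There we remove one particle and control the field of the others by a variance inequality. This is a version, for Slater determinants, of the quantum Poincar\'e inequality for product states (see \cite[Proposition 8.2]{DT}), and it uses the Lipschitz constant of \cite{DMTL}. Commutator bounds of Lieb-Robinson type were applied to mean-field limits at fixed $\hbar$ in \cite{ES}. The square root in (\ref{eq:rough}) comes from weighting positions and momenta differently, as in the classical work \cite{LP}.

\section{Bounds on growth of fluctuations}\label{sec:growth}

Complex conjugation reverses time and preserves our hypotheses, so we take $t\ge0$. We write $a\lesssim b$ if $a\le Ce^{Ct}b$, where $t$ is the latest time involved. Differential equations are understood in the interaction picture, where the generators are strongly continuous and bounded on each sector. We use Gronwall's lemma in the following form, for locally bounded $f$:
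\begin{equation}\label{eq:gron}
f(t)\le ae^{Ct}+C\int_0^te^{C(t-s)}f(s)\,ds\quad\text{for all }t\qquad\Longrightarrow\qquad f(t)\le ae^{2Ct}.
\end{equation}

We begin with a formula for commutators. Estimates such as (\ref{eq:lip}) are known from the theory of operator Lipschitz functions \cite{AP}. We will also need the formula itself.

\begin{lem}\label{lm:comm}
Let $\xi$ be one of the multiplication operators $x_j$ or $x_i-x_j$, let $A$ be bounded, and set $\D_qA=e^{iq\cdot\xi}Ae^{-iq\cdot\xi}-A$. Fix $g\in C_c^\infty$, supported in the unit ball, with $\int g=1$, and put $g_\Lambda=\Lambda^{-3}g(\cdot/\Lambda)$ for $\Lambda\ge1$. If $F$ is bounded and $\widehat F$ is supported in $|q|\le\Lambda$, then
\begin{equation}\label{eq:formula}
[F(\xi),A]=\int\big\{g_\Lambda(q)\,(\D_qA)\,F(\xi)-F^q(\xi)\,\D_qA\big\}\,dq,\qquad F^q=g_\Lambda(q-i\nabla)F .
\end{equation}
Here $\|F^q\|_\infty\le C\Lambda^{-3}\|F\|_\infty$, and $F^q=0$ for $|q|>2\Lambda$. Consequently, for all $F\in B^1_{\infty,1}$ and $1\le r\le\infty$,
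\begin{equation}\label{eq:lip}
\|[F(\xi),A]\|_r\le C\|F\|_{(1)}\sup_{|q|\le1}\|\D_qA\|_r .
\end{equation}
\end{lem}

\begin{proof}
For $F(x)=e^{ip\cdot x}$ we have $F^q=g_\Lambda(q+p)F$ and $(A+\D_qA)F(\xi)=F(\xi)(A+\D_{q-p}A)$. A change of variables gives (\ref{eq:formula}). By linearity the formula holds for $\widehat F\in C_c^\infty$. For general $F$, apply it to $F(x)\varphi(\eps x)$, with $\widehat\varphi\in C_c^\infty$ and $\varphi(0)=1$, and take the strong limit $\eps\to0$. The multiplier $g_\Lambda(q-i\nabla)$ is a convolution with a kernel of $L^1$ norm $C\Lambda^{-3}$, which gives the bound on $F^q$. To obtain (\ref{eq:lip}), apply (\ref{eq:formula}) to each $F_l$ and use $\|\D_qA\|_r\le\jp q\sup_{|q'|\le1}\|\D_{q'}A\|_r$.
\end{proof}

For a bounded operator $A$ on $L^2(\bR^{3n})$, with no symmetry imposed, define
\[ \ell_r^{(j)}(A)=\sup_{|z|\le1}\|[\tau_z^{(j)},A]\|_r,\qquad
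\bar\ell_r^{(j)}(A)=\ell_r^{(j)}(A)+\frac1N\sum_{i=1}^n\ell_r^{(i)}(A),\qquad
d_j(A)=\inf\|A-A'\| . \]
The infimum is over all $A'$ that act as the identity on particle $j$. The index $r=\infty$ is again omitted. The next proposition is proved in Section \ref{sec:prop}.

\begin{prp}\label{prp:prop}
Let $0<\hbar\le1$, $1\le n\le N$ and $\|V\|_{(2)}<\infty$. Let
\[ G(t)=\sum_{j=1}^n\big(-\hbar^2\Delta_j+\Phi_{j,t}(x_j)\big)+\frac1N\sum_{\{i,j\}\in\mathcal P}V(x_i-x_j). \]
Here $\mathcal P$ is any set of pairs, and each $\Phi_{j,t}$ is either zero or the convolution of $V$ with an $L^1$-continuous family of probability densities. If $i\hbar\partial_tA_t=[G(t),A_t]$, then for all $s,t\in\bR$ and $1\le r\le\infty$,
\begin{align}
\bar\ell_r^{(j)}(A_t)&\le Ce^{C|t-s|}\,\bar\ell_r^{(j)}(A_s),\label{eq:prop1}\\
d_j(A_t)&\le d_j(A_s)+Ce^{C|t-s|}\hbar^{-1}\bar\ell^{(j)}(A_s),\label{eq:prop2}
\end{align}
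where $C$ depends only on an upper bound for $\|V\|_{(2)}$. Moreover, in the setting of Theorem \ref{thm:main},
\begin{equation}\label{eq:prop3}
\ell_1(\omega_t)+\ell_1(\ohf_t)\lesssim\ell_1(\omega).
\end{equation}
\end{prp}

From now until the end of the proof of Theorem \ref{thm:main} we work in the setting of that theorem. We fix $T>0$ and redefine
\[ \kappa=N\hbar+\sup_{0\le s\le T}\max\big\{\ell_1(\omega_s),\ell_1(\ohf_s)\big\},\qquad\lambda=\kappa/(N\hbar). \]
By (\ref{eq:prop3}), this enlarges $\kappa$ by at most a factor $Ce^{CT}$. It thus suffices to prove the theorem with the new $\kappa$ for $t\le T$, with constants independent of $T$, and then to set $t=T$. Since $N\hbar=\hbar^{-2}$, we have
\begin{equation}\label{eq:chain}
\sqrt N\le\sqrt\kappa/\hbar\le\kappa\le3N .
\end{equation}

We define the fluctuation of a bounded one-particle operator $B$ by
\[ \delta_s(B)=\dG(B)-\tr B\omega_s . \]
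In particular, $\cN_s:=\cN(\omega_s)=\delta_s(1-2\omega_s)$. We recall three bounds from \cite[Lemma 3.1]{BPS}. The first two are $\|\dG(O)\|\le2\|O\|_1$ and $\|\dG(O)\phi\|\le\|O\|\|\dG(1)\phi\|$. The third says that $\int O(x;y)a_xa_y\phi$ and $\int O(x;y)a^*_xa^*_y\phi$ have norm at most $2\|O\|_2\|(\dG(1)+1)^{1/2}\phi\|$, where $a^*_x,a_x$ are the creation and annihilation operators.

The particle-hole transformation of $\omega_s$ turns $\cN_s$ into $\dG(1)$. It turns the contribution to $\delta_s(B)$ of the diagonal blocks of $B$ into some $\dG(O)$ with $\|O\|\le\|B\|$, and that of the off-diagonal blocks into pair creation and annihilation operators. Hence
\begin{equation}\label{eq:static}
\|\delta_s(B)\phi\|\le C\|[B,\omega_s]\|_2\,\|(\cN_s+1)^{1/2}\phi\|+\|B\|\,\|\cN_s\phi\| .
\end{equation}
The last term is absent if $B$ is off-diagonal with respect to $\omega_s$.

\medskip

Let $u(t,s)$ be the propagator of $-\hbar^2\Delta+V*\rho_t$. Given a final time $t$, we write $B_s=u(s,t)Bu(t,s)$. Then $\tr B_s\omega_s$ does not depend on $s$. Since
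\[ \Big[\sum_{i<j}V(x_i-x_j),\dG(B)\Big]=\int\wV(dq)\sum_{i\ne j}[e_q,B]^{(i)}e_{-q}^{(j)},\qquad V*\rho_s=\frac1N\int\wV(dq)\,e_q\tr e_{-q}\omega_s, \]
we obtain
\begin{equation}\label{eq:motion}
\frac{d}{ds}\,U_s^*\delta_s(B_s)U_s=U_s^*\cR_s(B_s)U_s,
\end{equation}
where
\begin{equation}\label{eq:R}
\cR_s(B)=\frac{i}{N\hbar}\int\wV(dq)\big\{\dG([e_q,B])\,\delta_s(e_{-q})-\dG([e_q,B]e_{-q})\big\}.
\end{equation}
We measure observables in the norm
\[ |B|_s=\|[B,\omega_s]\|_2+\sqrt\kappa\,\big(\|B\|+\hbar^{-1}\ell(B)\big). \]
From (\ref{eq:prop1}) with $n=1$, (\ref{eq:ell}) and (\ref{eq:chain}), we get
\begin{equation}\label{eq:norms}
|B_s|_s\le Ce^{C(t-s)}|B|_t,\qquad |e_q|_s\le C\jp q\sqrt\kappa,\qquad |B|_s\le C\frac{\sqrt\kappa}{\hbar}\|B\|\le C\kappa\|B\| .
\end{equation}

\begin{prp}\label{prp:mom}
Let $\psi$ be an $n$-particle vector with $n\le4N$, and put $\|\psi\|_*=\|(\cN_0+1)^{1/2}\psi\|+\kappa^{-1/2}\|\cN_0\psi\|$. Then
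\begin{equation}\label{eq:mom1}
\|\delta_t(B)\psi_t\|\lesssim|B|_t\,\|\psi\|_* .
\end{equation}
If moreover $\|\psi\|=1$ and $\cN_0\psi=k\psi$ with $k\le\kappa$, then
\begin{equation}\label{eq:mom2}
\|\delta_t(B)\delta_t(B')\psi_t\|\lesssim(k+1)\,|B|_t\,|B'|_t .
\end{equation}
\end{prp}

\begin{proof}
Let $a_1(t)$ and $a_2(t)$ be the suprema of the left sides of (\ref{eq:mom1}) and (\ref{eq:mom2}) over $|B|_t,|B'|_t\le1$. They are bounded for fixed $N$. On the $n$-particle sector $\|\dG(Z)\|\le4N\|Z\|$. Also $\|[e_q,B]\|\le\jp q\,\hbar\kappa^{-1/2}|B|_s$. Therefore
\begin{equation}\label{eq:Rbd}
\|\cR_s(B)\phi\|\le C\kappa^{-1/2}|B|_s\int|\wV|(dq)\,\jp q\big(\|\delta_s(e_{-q})\phi\|+\|\phi\|\big).
\end{equation}
By (\ref{eq:static}), $\|\delta_0(B)\phi\|\le C|B|_0\|\phi\|_*$. Integrating (\ref{eq:motion}) and using (\ref{eq:norms}) and (\ref{eq:V}), we find
\[ a_1(t)\le Ce^{Ct}\|\psi\|_*+C\int_0^te^{C(t-s)}\big(a_1(s)+\|\psi\|\big)\,ds . \]
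Now (\ref{eq:gron}) gives (\ref{eq:mom1}).

\medskip

Under the second assumption, $\psi$ and $\delta_0(B')\psi$ lie in the subspace $\cN_0\le k+2$, on which $\|\phi\|_*\le C\sqrt{k+1}\,\|\phi\|$. Hence $a_2(0)\le C(k+1)$ and $a_1(t)\lesssim\sqrt{k+1}$. The derivative of $U_s^*\delta_s(B_s)\delta_s(B'_s)\psi_s$ is
\[ U_s^*\big\{\cR_s(B_s)\delta_s(B'_s)+\delta_s(B_s)\cR_s(B'_s)\big\}\psi_s . \]
To the first term we apply (\ref{eq:Rbd}). In the second we use $[\delta_s(B),\dG(Z)]=\dG([B,Z])$ to move the factors $\dG$ in (\ref{eq:R}) to the left. This gives
\[ \begin{split}\|\delta_s(B)\cR_s(B')\psi_s\|\le C\kappa^{-1/2}|B'|_s\int|\wV|(dq)\,\jp q\Big\{&\|\delta_s(B)\delta_s(e_{-q})\psi_s\|+\|\delta_s(B)\psi_s\|\\&+\|B\|\big(\|\delta_s(e_{-q})\psi_s\|+1\big)\Big\}.\end{split} \]
Both terms are thus at most $C|B_s|_s|B'_s|_s\,(a_2(s)+a_1(s)+1)$. We conclude with (\ref{eq:norms}) and (\ref{eq:gron}).
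\end{proof}

We will need a better bound on the covariance of two fluctuations than the Cauchy-Schwarz inequality provides. To treat the trace norm and the operator norm together, we let $\nu$ stand for either of the norms
\[ \nu(B)=\kappa\|B\|\qquad\text{or}\qquad\nu(B)=\|B\|_1 . \]
In both cases $\nu(B^*)=\nu(B)$, $\nu(ABA')\le\|A\|\nu(B)\|A'\|$, and
\begin{equation}\label{eq:nu1}
\|B[e_q,\omega_s]\|_1\le2\jp q\,\nu(B).
\end{equation}

\begin{prp}\label{prp:cov}
Let $\psi$ be a normalized vector with $N+k$ particles and no holes, where $0\le k\le\kappa$. Then, for all $B$ and all $p\in\bR^3$,
\begin{align}
\|\delta_t(B)\psi_t\|&\lesssim(k+1)^{1/2}\,\nu(B),\label{eq:nu2}\\
\big|\langle\psi_t,\delta_t(B)\delta_t(e_p)\psi_t\rangle\big|&\lesssim(k+1)^{3/2}\,\lambda\,\jp p\,\nu(B).\label{eq:cov}
\end{align}
\end{prp}

\begin{proof}
We have $\cN_0\psi=k\psi$. For the first choice of $\nu$, (\ref{eq:nu2}) follows from (\ref{eq:mom1}) and (\ref{eq:norms}). For the second it follows from $\|\dG(B)\|\le2\|B\|_1$.

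Let $b(t)$ be the supremum, over $B$ and $p$, of the left side of (\ref{eq:cov}) divided by $\jp p\nu(B)$. Put $O=e_p$. We estimate $\langle\psi_s,\delta_s(B_s)\delta_s(O_s)\psi_s\rangle$ at $s=0$, and then the two terms in its derivative.

\medskip

\emph{The initial value.} Since $\psi$ has no holes, $\dG(\omega A\op)\psi=0$ and
\[ \delta_0(A)\psi=\dG(\op A\omega)\psi+\dG(\op A\op)\psi \]
for every bounded $A$. The first vector on the right has one hole. The second has none, and its norm is at most $\min\{k\|A\|,2\nu(A)\}$. It follows that
\[ \begin{split}\langle\psi,\delta_0(B_0)\delta_0(O_0)\psi\rangle=\;&\tr\omega B_0\op[O_0,\omega]-\langle\psi,\dG(\op O_0\,\omega B_0\op)\psi\rangle\\&+\langle\dG(\op B_0^*\op)\psi,\dG(\op O_0\op)\psi\rangle .\end{split} \]
We have $[O_0,\omega]=u(0,t)[e_p,\omega_t]u(t,0)$. By (\ref{eq:nu1}), the right side is bounded by $C(\jp p+k)\nu(B)$.

\medskip

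\emph{The term $\cR_s(B_s)\delta_s(O_s)$.} Let $Z$ be $[e_q,B_s]$ or $[e_q,B_s]e_{-q}$. Cyclicity of the trace and (\ref{eq:nu1}) give $|\tr Z\omega_s|\le2\jp q\nu(B)$. Together with (\ref{eq:nu2}), this yields
\[ \|\dG(Z)^*\psi_s\|\lesssim(k+1)^{1/2}\jp q\,\nu(B). \]
By Proposition \ref{prp:mom} and (\ref{eq:norms}),
\[ \|\delta_s(e_{-q})\delta_s(O_s)\psi_s\|+\|\delta_s(O_s)\psi_s\|\lesssim(k+1)\,\kappa\,\jp q\jp p . \]
Inserting both bounds in (\ref{eq:R}), we get
\[ |\langle\psi_s,\cR_s(B_s)\delta_s(O_s)\psi_s\rangle|\lesssim(k+1)^{3/2}\lambda\jp p\nu(B). \]

\emph{The term $\delta_s(B_s)\cR_s(O_s)$.} Now let $Z=[e_q,O_s]$, so that $\|Z\|\le Ce^{C(t-s)}\hbar\jp p\jp q$. The integrand of $\cR_s(O_s)$ is
\[ (\tr Z\omega_s)\,\delta_s(e_{-q})+\delta_s(Z)\delta_s(e_{-q})-\dG(Ze_{-q}). \]
Since $|\tr Z\omega_s|\le N\|Z\|$, the first summand contributes at most $Ce^{C(t-s)}\jp p\nu(B)\,b(s)$. For the other two, (\ref{eq:mom2}) and (\ref{eq:norms}) give
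\[ \|\delta_s(Z)\delta_s(e_{-q})\psi_s\|+\|\dG(Ze_{-q})\psi_s\|\lesssim\Big((k+1)\frac\kappa\hbar\jp q+N\Big)\|Z\|\lesssim(k+1)\,\kappa\jp p\jp q^2 . \]
We pair these vectors with $\delta_s(B_s^*)\psi_s$ and use (\ref{eq:nu2}). Their contribution is then $\lesssim(k+1)^{3/2}\lambda\jp p\nu(B)$.

\medskip

Altogether, $b(t)\le Ce^{Ct}(k+1)^{3/2}\lambda+C\int_0^te^{C(t-s)}b(s)\,ds$, and (\ref{eq:gron}) proves (\ref{eq:cov}).
\end{proof}

\section{Proof of main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove the bounds for $E_t=\gamma_t-\omega_t$. The bounds for $\gamma_t-\ohf_t$ then follow from Proposition \ref{prp:HF}.

\medskip

\emph{Step 1: An integral inequality.} Let $\psi$ be as in Proposition \ref{prp:cov}. The Slater determinant is the case $k=0$. By (\ref{eq:motion}),
\[ \tr BE_t=\tr B_0E_0+\int_0^t\langle\psi_s,\cR_s(B_s)\psi_s\rangle\,ds . \]
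With $Z=[e_q,B_s]$, the expectation of the integrand in (\ref{eq:R}) equals
\[ (\tr Z\omega_s)(\tr e_{-q}E_s)+\langle\psi_s,\delta_s(Z)\delta_s(e_{-q})\psi_s\rangle-\langle\psi_s,\delta_s(Ze_{-q})\psi_s\rangle-\tr Ze_{-q}\omega_s . \]
Proposition \ref{prp:cov} bounds the second and third terms. For the fourth, write $\D_qA=e_qAe_{-q}-A$, so that $Ze_{-q}=\D_qB_s$. Since $\wV$ is even,
\begin{equation}\label{eq:sym}
\int\wV(dq)\,\tr\,(\D_qB_s)\,\omega_s=-\frac12\int\wV(dq)\,\tr\,(\D_qB_s)(\D_q\omega_s).
\end{equation}
By (\ref{eq:nu1}), the last trace is at most $2\jp q\nu(Z)$ in absolute value. Finally, $E_0\ge0$ and $\tr E_0=k$. We arrive at
\begin{equation}\label{eq:star}
\begin{split}|\tr BE_t|\le k\|B\|+\frac1{N\hbar}\int_0^tds\int|\wV|(dq)\Big\{&\big|\tr[e_q,B_s]\omega_s\big|\,\big|\tr e_{-q}E_s\big|\\&+Ce^{Ct}(k+1)^{3/2}\lambda\jp q\,\nu([e_q,B_s])\Big\}.\end{split}
\end{equation}

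\emph{Step 2: Proof of (\ref{eq:main}) and (\ref{eq:obs}).} Let $\beta(t)=\sup_p|\tr e_pE_t|/\jp p$. In (\ref{eq:star}) take $B=e_p$ and $\nu=\kappa\|\cdot\|$. Since $\|[e_q,B_s]\|\le Ce^{C(t-s)}\hbar\jp p\jp q$, we obtain
\[ \beta(t)\le k+Ce^{Ct}(k+1)^{3/2}\frac{\lambda\kappa}N+C\int_0^te^{C(t-s)}\beta(s)\,ds . \]
Hence
\begin{equation}\label{eq:beta}
\beta(t)\lesssim k+(k+1)^{3/2}\lambda\kappa/N .
\end{equation}
Now let $k=0$. For both choices of $\nu$ we have $(\kappa/N)|\tr Z\omega_s|\le3\nu(Z)$. Inserting (\ref{eq:beta}) in (\ref{eq:star}) therefore gives
\[ |\tr BE_t|\lesssim\frac{\lambda}{N\hbar}\int_0^tds\int|\wV|(dq)\,\jp q\,\nu([e_q,B_s]). \]
For $\nu=\kappa\|\cdot\|$ we use $\|[e_q,B_s]\|\lesssim\jp q\ell(B)$. This proves (\ref{eq:obs}), and hence $\|E_t\|_1\lesssim\lambda^2$. For $\nu=\|\cdot\|_1$ we get $\|E_t\|\lesssim\lambda/(N\hbar)$. The inequality $\|E_t\|_r\le\|E_t\|_1^{1/r}\|E_t\|^{1-1/r}$ now yields (\ref{eq:main}).

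\medskip

\emph{Step 3: Proof of (\ref{eq:noholes}).} The density $\gamma_t$ is a convex combination of the densities of the normalized components of $\psi_t$ with fixed particle number. So we may assume that $\psi$ has $N+k$ particles. If $k\le\kappa$, we insert (\ref{eq:beta}) and $|\tr[e_q,B_s]\omega_s|\le\jp q\kappa\|B\|$ in (\ref{eq:star}), and find $\|E_t\|_1\lesssim(k+1)^{3/2}\lambda^2$. If $k>\kappa\ge N^{2/3}$, then $\|E_t\|_1\le2N+k\le3k^{3/2}$.

\medskip

\emph{Step 4: Proof of (\ref{eq:pert}).} We claim that
\begin{equation}\label{eq:number}
\langle\phi_t,\cN_t\phi_t\rangle\lesssim\lambda^2\langle\phi,(\cN_0+1)\phi\rangle\qquad\text{for all }\phi\in\cF .
\end{equation}
It suffices to consider $n$-particle vectors. For $n>4N$ the claim follows from $\cN_t\le n+N$ and $\cN_0\ge n-N$.

For $n\le4N$ we use (\ref{eq:motion}) with $B_s=1-2\omega_s$. The operator $[e_q,\omega_s]$ is off-diagonal, with trace norm at most $\jp q\kappa$ and Hilbert-Schmidt norm at most $C\jp q\sqrt\kappa$. By (\ref{eq:static}) and (\ref{eq:mom1}),
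\[ \Big|\frac d{ds}\langle\phi_s,\cN_s\phi_s\rangle\Big|\lesssim\lambda\|\phi\|_*\,\|(\cN_s+1)^{1/2}\phi_s\| . \]
Thus $\|(\cN_t+1)^{1/2}\phi_t\|\lesssim\lambda\|\phi\|_*$. This proves (\ref{eq:number}) on the subspace $\cN_0\le\kappa$.

Using $\|\dG([e_q,\omega_s])\|\le2\jp q\kappa$ instead of (\ref{eq:static}), we get $\|\cR_s(1-2\omega_s)\phi_s\|\lesssim\lambda\sqrt\kappa\|\phi\|_*$. Hence $\|\cN_t\phi_t\|\lesssim\lambda\|(\cN_0+\kappa)\phi\|$ for all $n$-particle vectors $\phi$. Since the square root is operator monotone, $U_t^*\cN_tU_t\lesssim\lambda(\cN_0+\kappa)$. This proves (\ref{eq:number}) on the subspace $\cN_0>\kappa$. The triangle inequality for $\|\cN_t^{1/2}U_t\phi\|$ gives the general case.

Since $\gamma_t^2\le\gamma_t$, we have
\[ \|E_t\|_2^2\le\tr(\gamma_t-2\gamma_t\omega_t+\omega_t)=\langle\psi_t,\cN_t\psi_t\rangle . \]
Each of the two diagonal blocks of $E_t$ with respect to $\omega_t$ has a sign, and their trace norms add up to $\langle\psi_t,\cN_t\psi_t\rangle$. The off-diagonal blocks have rank at most $N$. So $\|E_t\|_1\le\langle\psi_t,\cN_t\psi_t\rangle+2\sqrt N\|E_t\|_2$, and (\ref{eq:pert}) follows from (\ref{eq:number}).
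\end{proof}

Theorem \ref{thm:rough} will follow by scaling from the next statement, in which $N$ and $\hbar$ are independent.

\begin{prp}\label{prp:besov}
Let $N\ge1$, $0<\hbar\le1$ and $\|V\|_{(2)}\le1$. There is a universal constant $C$ such that every $N$-particle Slater determinant satisfies
\[ \|\gamma_t-\omega_t\|_1\le Ce^{C|t|}\hbar^{-2}. \]
\end{prp}

\begin{proof}
For $0\le n\le N$, let $\cS_n$ be the set of normalized $n$-particle Slater determinants with orbitals in $\Ran\omega$. For $\phi\in\cS_n$, let $\gamma^\phi_t$ be the reduced density of $U_t\phi$. We compare all of these densities with the same $\omega_t$. Put $\theta_n=N-n+\hbar^{-1}$ and
\[ \beta(t)=\sup\big\{\theta_n^{-1}\,|\tr F(\gamma_t^\phi-\omega_t)|\ :\ 0\le n\le N,\ \phi\in\cS_n,\ \|F\|_{(1)}\le1\big\}, \]
where $F$ acts by multiplication. The terms with $n=0$ are at most one.

Fix $n\ge1$ and $\phi\in\cS_n$, with reduced density $\pi\le\omega$. Let $P$ be the orthogonal projection onto $L^2(\bR^3)\otimes\bigwedge^{n-1}\Ran\pi$. Then $P\phi=\phi$, and $P$ commutes with every operator acting on the first particle only.

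\medskip

\emph{Step 1: A variance inequality.} If $n\ge2$ and $A$ commutes with the permutations of the particles $2,\dots,n$, then
\begin{equation}\label{eq:poinc}
\|(1-P)AP\|+\|PA(1-P)\|\le2\sqrt N\,d_2(A).
\end{equation}
Indeed, let $f=Pf$. Then $Af$ is antisymmetric in $x_2,\dots,x_n$, and on such vectors $1-P\le\sum_{j\ge2}(1-\pi^{(j)})$. If $A'$ acts as the identity on particle $2$, then $(1-\pi^{(2)})A'f=0$. Hence
\[ \|(1-P)Af\|^2\le(n-1)\|(1-\pi^{(2)})(A-A')f\|^2\le N\|A-A'\|^2\|f\|^2 . \]
The same argument applies to $A^*$. For $n=1$ we have $P=1$, and all terms below that contain $1-P$ vanish.

\medskip

\emph{Step 2: The field seen by the first particle.} Let $W_s=u(s,0)\otimes e^{-iH^{(n-1)}s/\hbar}$ and
\[ Y_s[F]=\sum_{j=2}^nF(x_1-x_j)-N(F*\rho_s)(x_1). \]
The generator of $W_s$ is $H^{(n)}-N^{-1}Y_s[V]$, and Proposition \ref{prp:prop} applies to it. We claim that $\widehat Y=W_s^*Y_s[F]W_s$ satisfies
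\begin{equation}\label{eq:Y}
\|P\widehat YP\|\le4\theta_n\beta(s)\|F\|_{(1)},\qquad \|(1-P)\widehat YP\|+\|P\widehat Y(1-P)\|\lesssim\sqrt N\|F\|_{(1)} .
\end{equation}
The factor $u(s,0)$ commutes with $P$ and does not affect these norms. What remains is a direct integral over $x_1$. So it is enough to prove (\ref{eq:Y}) with $x_1$ replaced by a fixed point $a\in\bR^3$, that is, with $Y_s[F]$ replaced by
\[ Y^a=\sum_{j=2}^nF(a-x_j)-\tr F(a-\cdot)\,\omega_s . \]

Since $\Ran\pi$ has dimension $n$, every unit vector of $\bigwedge^{n-1}\Ran\pi$ is a Slater determinant, and belongs to $\cS_{n-1}$. The numerical radius of $PW_s^*Y^aW_sP$ is therefore at most $\theta_{n-1}\beta(s)\|F\|_{(1)}$. The norm is at most twice the numerical radius, and $\theta_{n-1}\le2\theta_n$. This gives the first bound.

For the second, note that $d_2(Y^a)\le\|F\|_\infty$ and $\bar\ell^{(2)}(Y^a)\le2\hbar\|\nabla F\|_\infty$. By (\ref{eq:prop2}), $d_2(W_s^*Y^aW_s)\lesssim\|F\|_{(1)}$. Now apply (\ref{eq:poinc}).

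\medskip

\emph{Step 3: Duhamel's formula.} Let $B$ be a bounded one-particle operator, and put $A_s=U_{t-s}^*B^{(1)}U_{t-s}$. Differentiating $W_s^*A_sW_s$ in $s$, we find
\begin{equation}\label{eq:duh}
\tr B\big(\gamma^\phi_t-u(t,0)\pi u(0,t)\big)=\frac{in}{N\hbar}\int_0^t\big\langle W_s\phi,\big[Y_s[V],A_s\big]W_s\phi\big\rangle\,ds .
\end{equation}
We have $\bar\ell^{(1)}(B^{(1)})\le2\ell(B)$. For $j\ge2$ we have $\bar\ell^{(j)}(B^{(1)})=\ell(B)/N$ and $d_j(B^{(1)})=0$. Proposition \ref{prp:prop}, applied first to $U$ and then to $W$, gives
\begin{equation}\label{eq:As}
\ell^{(1)}(A_s)\le Ce^{C(t-s)}\ell(B),\qquad\sum_{j\ge2}\ell^{(j)}(A_s)\lesssim\ell(B),\qquad d_2(W_s^*A_sW_s)\lesssim\frac{\ell(B)}{N\hbar}.
\end{equation}
Let $Z_q=e^{iq\cdot x_1}A_se^{-iq\cdot x_1}-A_s$ and $\widehat Z_q=W_s^*Z_qW_s$. The unitary $W_s^*e^{iq\cdot x_1}W_s$ commutes with $P$. So (\ref{eq:As}) and (\ref{eq:poinc}) imply
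\begin{equation}\label{eq:Z}
\|\widehat Z_q\|\le Ce^{C(t-s)}\jp q\,\ell(B),\qquad\|(1-P)\widehat Z_qP\|+\|P\widehat Z_q(1-P)\|\lesssim\frac{\ell(B)}{\sqrt N\hbar}.
\end{equation}

Take $F=V_l$ and $\Lambda=2^l$. We apply (\ref{eq:formula}) to $F*\rho_s$ with $\xi=x_1$, and to $F$ with $\xi=x_1-x_j$. In the first case $\D_qA_s=Z_q$. In the second, $\|\D_qA_s-Z_q\|\le\jp q\,\ell^{(j)}(A_s)$. Summing over $j$ and using (\ref{eq:As}), we obtain
\[ \Big\|\big[Y_s[F],A_s\big]-\int_{|q|\le2\Lambda}\big\{g_\Lambda(q)\,Z_q\,Y_s[F]-Y_s[F^q]\,Z_q\big\}\,dq\Big\|\lesssim\Lambda\|F\|_\infty\,\ell(B). \]
We conjugate the integral with $W_s$, take the expectation in $\phi=P\phi$, and insert $1=P+(1-P)$ between the factors $Y$ and $Z$. Note that $\|F\|_{(1)}+\Lambda^3\|F^q\|_{(1)}\le C\Lambda\|F\|_\infty$. By (\ref{eq:Y}) and (\ref{eq:Z}),
\[ \big|\big\langle W_s\phi,\big[Y_s[V_l],A_s\big]W_s\phi\big\rangle\big|\le C\,4^l\|V_l\|_\infty\,\ell(B)\,\big(e^{C(t-s)}\theta_n\beta(s)+e^{Ct}\hbar^{-1}\big). \]

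\emph{Step 4: Conclusion.} We sum over $l$ and use $\hbar^{-1}\le\theta_n$. Then (\ref{eq:duh}) gives
\begin{equation}\label{eq:concl}
\big|\tr B\big(\gamma^\phi_t-u(t,0)\pi u(0,t)\big)\big|\le C\theta_n\frac{\ell(B)}\hbar\Big(e^{Ct}+\int_0^te^{C(t-s)}\beta(s)\,ds\Big).
\end{equation}
If $B=F$ with $\|F\|_{(1)}\le1$, then $\ell(B)\le C\hbar$. Moreover $\|\omega_t-u(t,0)\pi u(0,t)\|_1=N-n\le\theta_n$. Taking the supremum over $n$, $\phi$ and $F$, we find
\[ \beta(t)\le Ce^{Ct}+C\int_0^te^{C(t-s)}\beta(s)\,ds, \]
so that $\beta(t)\lesssim1$. For $n=N$, (\ref{eq:concl}) now reads $|\tr B(\gamma_t-\omega_t)|\lesssim\hbar^{-2}\ell(B)\le2\hbar^{-2}\|B\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Let $V'=\sum_{2^l\le N^2}V_l$. There is a universal $C_0\ge1$ such that $M=C_0M_N$ satisfies $\|V'\|_{(2)}\le M$ and $\|V-V'\|_\infty\le MN^{-2}$. Let $\gamma'_t$ and $\omega'_t$ be the reduced density and the Hartree solution for the potential $V'$, with the same initial data.

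The two $N$-body Hamiltonians differ by at most $M/N$ in norm. Hence $\|\gamma_t-\gamma'_t\|_1\le2Mt/\hbar$. Next, $\|X_t\|_2\le N^{-1/2}\|V\|_\infty$, and so $\|[X_t,\ohf_t]\|_1\le2\|V\|_\infty$. Thus both $\ohf_t$ and $\omega_t$ solve the Hartree equation for $V'$ up to an additive term of trace norm at most $CM$.

Dividing the equations for $V'$ by $M$ brings them to the same form, with potential $V'/M$, Planck constant $\hbar/\sqrt M$ and time $\sqrt M\,t$. Proposition \ref{prp:besov} and Lemma \ref{lm:stab} then give
\[ \|\gamma'_t-\omega'_t\|_1+\|\ohf_t-\omega'_t\|_1+\|\omega_t-\omega'_t\|_1\le Ce^{C\sqrt M\,t}M\hbar^{-2}. \]
Since $\hbar^{-2}=N^{2/3}$, this proves (\ref{eq:rough}).
\end{proof}

\section{Propagation of commutator bounds}\label{sec:prop}

The following argument adapts \cite[Proposition 3.4]{BPS} to finite translations and to many particles.

\begin{proof}[Proof of Proposition \ref{prp:prop}]
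We take $s\le t$; the other case is the same. Fix $j$ and $z=(q,y)$ with $|z|\le1$. For $\sigma\in[s,t]$, put $y_\sigma=y+2(t-\sigma)q$ and
\[ \tau(\sigma)=e^{-i(t-\sigma)\hbar\Delta_j}\,\tau_z^{(j)}\,e^{i(t-\sigma)\hbar\Delta_j}=\tau^{(j)}_{(q,y_\sigma)} . \]
The operator $\tau(\sigma)A_\sigma\tau(\sigma)^*$ evolves with the Hamiltonian $G'(\sigma)$ obtained from $G(\sigma)$ by replacing $x_j$ with $x_j+\hbar y_\sigma$. Therefore $Q_\sigma=\tau(\sigma)A_\sigma\tau(\sigma)^*-A_\sigma$ solves
\[ i\hbar\partial_\sigma Q_\sigma=[G'(\sigma),Q_\sigma]+[G'(\sigma)-G(\sigma),A_\sigma]. \]
Bernstein's inequality gives $\|F(\cdot+a)-F\|_{(1)}\le C|a|\|F\|_{(2)}$, and $\|\Phi_{j,\sigma}\|_{(2)}\le\|V\|_{(2)}$. For $\xi=x_j-x_i$, the supremum in (\ref{eq:lip}) is at most $\ell_r^{(j)}(A)+\ell_r^{(i)}(A)$. Hence
\[ \|[G'(\sigma)-G(\sigma),A_\sigma]\|_r\le C\hbar\jp{t-\sigma}\,\bar\ell_r^{(j)}(A_\sigma). \]
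Also $\|Q_s\|_r\le C\jp{t-s}\,\ell_r^{(j)}(A_s)$. Duhamel's formula and the supremum over $z$ yield
\[ \ell_r^{(j)}(A_t)\le C\jp{t-s}\,\ell_r^{(j)}(A_s)+C\int_s^t\jp{t-\sigma}\,\bar\ell_r^{(j)}(A_\sigma)\,d\sigma . \]
Since $N^{-1}\sum_i\bar\ell_r^{(i)}\le2\bar\ell_r^{(j)}$, the same inequality holds with $\bar\ell_r^{(j)}$ throughout. Gronwall's lemma gives (\ref{eq:prop1}).

\medskip

Let $G_j$ be obtained from $G$ by deleting the pair interactions of particle $j$. Its propagator is the product of a unitary acting on particle $j$ and a unitary acting on the others. It therefore preserves $d_j$. By (\ref{eq:lip}), $\|[G-G_j,A_\sigma]\|\le C\bar\ell^{(j)}(A_\sigma)$. Duhamel's formula and (\ref{eq:prop1}) give (\ref{eq:prop2}).

\medskip

For $\omega_t$, the bound (\ref{eq:prop3}) is the case $n=r=1$ of (\ref{eq:prop1}). For $\ohf_t$ we treat the exchange term as a source. We have
\begin{equation}\label{eq:X}
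X_s=\frac1N\int\wV(dq)\,e_q\,\ohf_s\,e_{-q}.
\end{equation}
In $[X_s,\ohf_s]$ we may replace $e_q\ohf_se_{-q}$ by $e_q\ohf_se_{-q}-\ohf_s$. This shows that $\|[X_s,\ohf_s]\|_1\le CN^{-1}\ell_1(\ohf_s)$. Duhamel's formula for the propagator of $-\hbar^2\Delta+V*\rho_t^{\mathrm{HF}}$, together with (\ref{eq:prop1}) and $\ell_1\le2\|\cdot\|_1$, gives
\[ \ell_1(\ohf_t)\le Ce^{Ct}\ell_1(\omega)+\frac C{N\hbar}\int_0^t\ell_1(\ohf_s)\,ds . \]
Since $N\hbar\ge1$, this implies (\ref{eq:prop3}).
\end{proof}

\section{Optimality of the bounds}\label{sec:opt}

In this section we prove Theorem \ref{thm:opt}. For $0\le\gamma\le1$ and any projection $\Pi$, we have $\gamma(1-\gamma)=(1-\gamma)(\gamma-\Pi)-(\gamma-\Pi)\Pi$. Hence
\begin{equation}\label{eq:dist}
\dist_r(\gamma)\ge\tfrac12\|\gamma(1-\gamma)\|_r .
\end{equation}

We need a localization estimate. Let $p=-i\eps\partial_x$ on $\bR$, and let $h_0,h_1,\dots$ be the normalized eigenfunctions of $p^2+x^2$. Writing $x+2tp$ in terms of ladder operators gives $\|(x+2tp)^kh_n\|\le(10\eps(n+k))^{k/2}$ for $|t|\le1$. With $k=\lfloor1/\eps\rfloor$ we get
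\begin{equation}\label{eq:loc}
\big\|\mathbf 1(|x|>10)\,e^{-itp^2/\eps}h_n\big\|\le2^{-\lfloor1/\eps\rfloor}\qquad\text{for }|t|\le1,\ \eps n\le1 .
\end{equation}

The first example realizes the one-axis twisting model of Kitagawa and Ueda \cite{KU}.

\begin{proof}[Proof of Theorem \ref{thm:opt} (i)]
Choose an even $V\in C_c^\infty$ with $V(x)=1$ for $|x|\le40$ and $V(x)=0$ for $|x|\ge80$. Take $\eps=\hbar$. Order the functions $h_{n_1}\otimes h_{n_2}\otimes h_{n_3}$ by increasing $\max_in_i$, and keep the first $N$. Translate them by $(100\sigma,0,0)$, for $\sigma\in\{-1,0,1\}$.

By (\ref{eq:loc}), these $3N$ functions have Gram matrix $1+O(N^{-\infty})$. Multiplying by the inverse square root of this matrix, we obtain orthonormal functions $f_j^\sigma$. For $0\le t\le1$, the free evolution of $f_j^\sigma$ is supported in the cube $(100\sigma,0,0)+[-10,10]^3$, up to $O(N^{-\infty})$ in norm.

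Let $\omega$ be the projection onto the orbitals
\[ (f_j^{1}+f_j^{-1})/\sqrt2\quad(1\le j\le m),\qquad f_j^0\quad(1\le j\le N-m). \]
Then $\tr(x^2-\hbar^2\Delta)\omega\le CN$. Let $\Pi_L$ be the projection onto the Hermite functions with $\max_in_i<L$, where $L=\lfloor(N-m)^{1/3}\rfloor$. Its commutators with $x_i$ and with $\hbar\partial_i$ have trace norm $\sqrt{2\hbar L}\,L^2$, so $\ell_1(\Pi_L)\le CN^{2/3}$. Since $\|\omega-\Pi_L\|_1\le m+CN^{2/3}$, we conclude that $\kappa\le Cm$.

\medskip

Let $P_\sigma$ be the projection onto the span of $f_1^\sigma,\dots,f_N^\sigma$. We pass to the interaction picture of the free evolution. For $0\le t\le1$, the pair interaction acts on $\Ran P_\sigma\otimes\Ran P_{\sigma'}$ as the number $\delta_{\sigma\sigma'}$, up to $O(N^{-\infty})$ in norm. By Duhamel's formula, the evolution of the Slater determinant agrees, up to $O(N^{-\infty})$, with the one generated by
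\[ \frac1N\sum_{i<j}\sum_\sigma P_\sigma^{(i)}P_\sigma^{(j)} . \]

This evolution is explicit. The initial state is the superposition, with equal amplitudes, of the $2^m$ determinants whose first $m$ orbitals are $f_1^{\sigma_1},\dots,f_m^{\sigma_m}$, with $\sigma_j=\pm1$. At time one, each of them has acquired the phase $\exp(-\frac{i\theta}2\sum_{i<j}\sigma_i\sigma_j)$, up to a common factor. Here $\theta=1/(N\hbar)$. The reduced density is the direct sum of a projection and of $m$ blocks
\[ \frac12\begin{pmatrix}1&\cos^{m-1}\theta\\ \cos^{m-1}\theta&1\end{pmatrix}. \]
For this density, $\gamma(1-\gamma)$ has the eigenvalue $\frac14(1-\cos^{2m-2}\theta)$ with multiplicity $2m$. Since $m\theta^2\le1$, this eigenvalue is at least $cm\theta^2$. The claim follows from (\ref{eq:dist}).
\end{proof}

For the other two statements we use two layers of particles in unstable equilibrium. Write $x=(x^\parallel,x^\perp)\in\bR\times\bR^2$. Fix an even $w\in C_c^\infty(\bR)$, supported in $[-2,2]$, with
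\[ w(s)=3s^2\quad\text{for }|s|\le\tfrac14,\qquad w(s)=-(|s|-1)^2\quad\text{for }\tfrac34\le|s|\le\tfrac54 . \]

\begin{lem}\label{lm:unst}
Let $V$ be even and bounded, and let $N$ be even and large enough, depending on $\|V\|_\infty$. Let $1\le\mu\le\log N$ and $N^{-1/8}\le R\le1$, and put $v(s)=\mu^2R^2w(s/R)$. Assume that
\begin{equation}\label{eq:close}
|V(x)-v(x^\parallel)|\le N^{-2}\qquad\text{for }|x^\parallel|\le2R,\ |x^\perp|\le30N^{1/6}.
\end{equation}
Then there is a Slater determinant with $\tr(-\hbar^2\Delta)\omega\le CN$ such that $\dist_1(\gamma_{t_*})\ge N/3$ at the time $t_*=\log(N\log N)/(4\mu)$.
\end{lem}

\begin{proof}
\emph{Step 1: A quadratic model.} Consider $N$ distinguishable particles on the line, with positions $s_j$ and momenta $p_j=-i\hbar\partial_{s_j}$. Put $y_j=s_j$ for $j\le N/2$ and $y_j=s_j-R$ for $j>N/2$. Where $\max_j|y_j|\le R/8$, the interaction $v(s_i-s_j)$ equals $3\mu^2(y_i-y_j)^2$ for two particles in the same group, and $-\mu^2(y_i-y_j)^2$ otherwise.

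Introduce orthonormal coordinates
\[ \zeta=\frac1{\sqrt N}\sum_jy_j,\qquad\eta=\frac1{\sqrt N}\Big(\sum_{j\le N/2}y_j-\sum_{j>N/2}y_j\Big),\qquad y'\in\bR^{N-2}. \]
In the region above,
\[ \frac1N\sum_{i<j}v(s_i-s_j)=\mu^2|y'|^2-\mu^2\eta^2 . \]
Let $\Psi_0$ be the ground state of $\sum_j(p_j^2+\mu^2y_j^2)$, which is a product state. Let $\Psi_t$ be its evolution under $\sum_jp_j^2+\mu^2|y'|^2-\mu^2\eta^2$. This is a centered Gaussian state.

We compute covariance matrices in the variables $\sqrt{2\mu/\hbar}\,y$ and $\sqrt{2/(\mu\hbar)}\,p$, in which the initial covariance is the identity. The modes $y'$ are stationary. The covariance $\Sigma_\eta$ of the mode $\eta$ has eigenvalues $e^{\pm4\mu t}$. The free mode $\zeta$ has $\|\Sigma_\zeta\|\le C(1+\mu t)^2$. Each one-particle marginal $\varrho_{j,t}$ of $\Psi_t$ is Gaussian, with covariance
\[ \Sigma=(1-2/N)\,\mathbf 1+N^{-1}(\Sigma_\eta+\Sigma_\zeta). \]
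At $t=t_*$ we have $\det\Sigma\ge\frac12\log N$. Therefore
\begin{equation}\label{eq:purity}
\tr\varrho_{j,t_*}^2=(\det\Sigma)^{-1/2}=o(1).
\end{equation}

For $t\le t_*$, the variance of each $y_j$ is at most $C\hbar\log N$, while $R^2\ge N^{1/12}\hbar$. By Gaussian tail bounds, $\Psi_t$ solves the one-dimensional Schr\"odinger equation with pair potential $v/N$, up to a term of norm $O(N^{-\infty})$.

\medskip

\emph{Step 2: Antisymmetrization.} Let $L=N^{1/6}$ and $\eps=\hbar/L=N^{-1/2}$. Choose $N$ distinct functions $\varphi_j(x^\perp)=L^{-1}(h_{n_1}\otimes h_{n_2})(x^\perp/L)$ with $n_1,n_2\le\sqrt N$. They satisfy $\|\hbar\nabla\varphi_j\|\le C$. By (\ref{eq:loc}), their free evolutions $\varphi_{j,t}$ are supported in $[-10L,10L]^2$ for $t\le L$, up to $O(N^{-\infty})$.

Let $\widetilde\psi_t$ be the normalized antisymmetrization of $\Psi_t\otimes\varphi_{1,t}\otimes\dots\otimes\varphi_{N,t}$. We take $\psi=\widetilde\psi_0$, which is a Slater determinant with kinetic energy at most $CN$. Since the $\varphi_{j,t}$ are orthonormal, the map $\Psi_t\mapsto\widetilde\psi_t$ is a linear isometry. It intertwines the one-dimensional dynamics for $v$ with the three-dimensional dynamics for $v(x^\parallel)$. The reduced density of $\widetilde\psi_t$ is
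\[ \widetilde\gamma_t=\sum_{j=1}^N\varrho_{j,t}\otimes|\varphi_{j,t}\rangle\langle\varphi_{j,t}| . \]

It follows that, in the state $\widetilde\psi_t$ with $t\le t_*$, all differences $x_i-x_j$ lie in the region (\ref{eq:close}), except with probability $O(N^{-\infty})$. Thus $\widetilde\psi_t$ solves (\ref{eq:schr}) up to a term of norm $O(N^{-1})$, and $\|\psi_{t_*}-\widetilde\psi_{t_*}\|\le Ct_*/(N\hbar)=o(1)$. Hence $\|\gamma_{t_*}-\widetilde\gamma_{t_*}\|_1=o(N)$. By (\ref{eq:purity}), $\tr\widetilde\gamma_{t_*}(1-\widetilde\gamma_{t_*})=N-o(N)$. We conclude with (\ref{eq:dist}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt} (ii) and (iii)]
For (ii), take $V(x)=w(x^\parallel)$, which satisfies (\ref{eq:V}), and apply Lemma \ref{lm:unst} with $\mu=R=1$.

\medskip

For (iii), let $N_k=2^{20^k}$, $\mu_k=\log N_k$, $R_k=N_k^{-1/8}$ and $r_k=N_k^{-2}$, for $k\ge1$. Fix an even $\vartheta\in C_c^\infty(\bR)$, supported in $[-2,2]$ and equal to one on $[-1,1]$. Define
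\[ V(x)=\sum_{k\ge1}\mu_k^2\,\Big\{R_k^2\,w(x^\parallel/R_k)-3(x^\parallel)^2\,\vartheta(x^\parallel/r_k)\Big\}\,\vartheta\Big(\frac{|x^\perp|}{30N_k^{1/6}}\Big). \]
The $k$-th summand has $L^1$ norm at most $C\mu_k^2N_k^{-1/24}$ and $C^{1,\alpha}$ norm at most $C\mu_k^2R_k^{1-\alpha}$. So $V$ has the stated integrability and regularity.

The $k$-th summand vanishes for $|x^\parallel|\le r_k$, and $2R_{k+1}\le r_k$. Hence the summands of index less than $k$ vanish for $|x^\parallel|\le2R_k$. Those of index greater than $k$, and the second term in the $k$-th bracket, add up to at most $C\mu_k^2N_k^{-4}$. For large $k$, (\ref{eq:close}) therefore holds with $N=N_k$, $\mu=\mu_k$ and $R=R_k$. Lemma \ref{lm:unst} applies, and $t_*\le1$.

It remains to bound $M_N$. The $k$-th summand is the difference of two functions $f$ with $\|\nabla^af\|_\infty\le C\mu_k^2\,b^{2-a}$ for $0\le a\le3$, where $b=R_k$ or $b=r_k$. For such a function,
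\[ 4^l\|f_l\|_\infty\le C\mu_k^2\min\big\{(2^lb)^2,(2^lb)^{-1}\big\}. \]
Summing over $2^l\le N^2$, we find $M_N\le C+C\sum_k\mu_k^2\min\{1,N^4N_k^{-1/4}\}$. The terms with $N_k\le N^{32}$ add up to $O(\log^2N)$, because $\mu_k$ grows geometrically. The others add up to at most $\sum_k\mu_k^2N_k^{-1/8}<\infty$.
\end{proof}

\appendix

\section{Comparison of the Hartree and Hartree-Fock dynamics}

\begin{prp}\label{prp:HF}
In the setting of Theorem \ref{thm:main}, the difference $E_t=\ohf_t-\omega_t$ satisfies the bounds (\ref{eq:main}) and (\ref{eq:obs}). In particular, $\|E_t\|_2^2\le\|E_t\|_1\le Ce^{C|t|}\lambda^2$.
\end{prp}

\begin{proof}
We use the notation of Section \ref{sec:growth}. By (\ref{eq:HF}),
\[ \frac d{ds}\tr B_sE_s=\frac i\hbar\tr\,\big[V*(\rho_s^{\mathrm{HF}}-\rho_s)-X_s,\,B_s\big]\,\ohf_s . \]
We insert (\ref{eq:X}), and replace $q$ by $-q$ in the term $\tr X_sB_s\ohf_s$. With $Z=[e_q,B_s]$, this gives
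\[ \frac d{ds}\tr B_sE_s=\frac i{N\hbar}\int\wV(dq)\Big\{(\tr Z\ohf_s)(\tr e_{-q}E_s)-\tr Z\ohf_se_{-q}\ohf_s\Big\}. \]
The last trace equals $\tr Ze_{-q}\ohf_s+\tr Z[\ohf_s,e_{-q}]\ohf_s$. Both (\ref{eq:sym}) and (\ref{eq:nu1}) hold with $\ohf_s$ in place of $\omega_s$, and they control these two terms. Hence $E_t$ satisfies (\ref{eq:star}), with $k=0$ and with $\ohf_s$ in place of $\omega_s$. Step 2 of the proof of Theorem \ref{thm:main} now applies without change.
\end{proof}

\begin{lem}\label{lm:stab}
Let $N\ge1$, $0<\hbar\le1$ and $\|V\|_{(2)}\le1$. Let $\widetilde\omega_t$ be projections of rank $N$, with normalized densities $\widetilde\rho_t$, such that $\widetilde\omega_0=\omega$ and
\[ i\hbar\partial_t\widetilde\omega_t=[-\hbar^2\Delta+V*\widetilde\rho_t,\widetilde\omega_t]+S_t,\qquad\|S_t\|_1\le a . \]
Then $\|\widetilde\omega_t-\omega_t\|_1\le Ce^{C|t|}a\,\hbar^{-2}$, with a universal constant $C$.
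\end{lem}

\begin{proof}
Let $E_t=\widetilde\omega_t-\omega_t$ and $\beta(t)=\sup_{\|F\|_{(1)}\le1}|\tr FE_t|$. Testing with $F=V_l(x-\cdot)$ and summing over $l$ gives $\|V*(\widetilde\rho_s-\rho_s)\|_{(1)}\le C\beta(s)/N$. By (\ref{eq:lip}) and (\ref{eq:prop1}),
\[ \begin{split}|\tr BE_t|&\le\frac1\hbar\int_0^t\Big(N\big\|[V*(\widetilde\rho_s-\rho_s),B_s]\big\|+a\|B\|\Big)ds\\&\le\frac C\hbar\int_0^t\Big(e^{C(t-s)}\ell(B)\beta(s)+a\|B\|\Big)ds .\end{split} \]
For $B=F$ we have $\ell(B)\le C\hbar\|F\|_{(1)}$, so (\ref{eq:gron}) gives $\beta(t)\lesssim a/\hbar$. We insert this bound and use $\ell(B)\le2\|B\|$ for general $B$.
\end{proof}

\end{document}
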